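\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Norm preserving extensions in the tridisk]{Norm preserving extensions in the tridisk and transfer function realizations on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every bounded holomorphic function on the surface $z_1+z_2+z_3=z_1z_2+z_2z_3+z_3z_1$ in the tridisk extends to the tridisk with the same norm, by means of a transfer function realization. The surface is not a holomorphic retract, so the Agler--McCarthy description of extension sets fails in three variables. Among relatively polynomially convex subsets of the tridisk, this surface is shown to be the only exception up to automorphisms.
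\end{abstract}
\maketitle

\section{Introduction}
Let $V$ be a nonempty subset of the polydisk $\DD^n$. We say that $V$ has the \emph{polynomial extension property} if for every polynomial $p$ there is a function $G\in H^\infty(\DD^n)$ with
\begin{equation*}
G|_V=p|_V,\qquad \|G\|_\infty=\sup_V|p|.
\end{equation*}
Any set whose closure contains the torus $\TT^n$ has this property trivially. It is therefore customary to assume that $V$ is \emph{relatively polynomially convex}, meaning that $\widehat V\cap\DD^n=V$, where $\widehat V$ is the polynomial hull of $\overline V$. A relatively polynomially convex set with the polynomial extension property will be called an \emph{extension set}. The same definition applies in other bounded domains. The study of such sets goes back to Rudin \cite[Section 7.5]{rudin}, and we begin with three examples.

1) A \emph{retract} is the range of a holomorphic map $r:\DD^n\to\DD^n$ with $r\circ r=r$. A bounded holomorphic function $f$ on a retract has the norm preserving extension $f\circ r$.

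2) In the Euclidean ball every extension set is a retract \cite{km1}. The symmetrized bidisk has extension sets which are not retracts; each is a union of two analytic disks \cite{aly}.

3) In the tridisk, consider the surface
\begin{equation}\label{E:K}
\K=\{z\in\DD^3: z_1+z_2+z_3=z_1z_2+z_2z_3+z_3z_1\}.
\end{equation}
It is not a retract. Kosi\'nski and Zwonek \cite{kz} showed that it is nevertheless a \emph{Carath\'eodory set}: its Carath\'eodory distance is the restriction of that of $\DD^3$. This amounts to norm preserving extension of data at two points of $\K$.
\vskip.1in

In two variables the problem was solved by Agler and McCarthy.

\begin{thm}[\cite{am}]\label{T:am}
Every extension set in $\DD^2$ is a retract.
\end{thm}

To our knowledge it has remained open whether the same is true in $\DD^3$, and in particular whether $\K$ is an extension set. Kosi\'nski and McCarthy \cite{km2} proved that one-dimensional algebraic extension sets in $\DD^3$ are retracts (see \cite{mac} for $\DD^n$), and that a two-dimensional extension set which is not a retract is a graph over each pair of coordinates. They later showed that $\K$ is, up to isomorphism, the only \emph{algebraic} Carath\'eodory set in $\DD^3$ which is not a retract \cite{km3}.

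In this paper we determine all extension sets in the tridisk. We use the mechanism of Jury's realization theorem \cite{jury}, which originates with Agler \cite{agler}. A separation argument turns a von Neumann inequality for commuting matrices into a Nevanlinna factorization, and the factorization gives a transfer function realization. If this can be done on $\K$ with the three coordinate functions, the realization is automatically defined on all of $\DD^3$. What is needed is a von Neumann inequality for three commuting contractions. This is false in general \cite{var}, but it turns out to be true on $\K$.

We need one piece of notation. Suppose that $S=(S_1,S_2,S_3)$ are simultaneously diagonalizable operators on a finite-dimensional Hilbert space $H$, with joint eigenvalues $x_a\in\K$ and joint eigenspaces $H_a$. For $f:\K\to M_N$, let $f(S)$ be the operator on $\CC^N\otimes H$ which acts as $f(x_a)\otimes I$ on $\CC^N\otimes H_a$.

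\begin{thm}\label{T:main}
For a function $f:\K\to M_N$ the following are equivalent.
\begin{itemize}
\item[{\bf 1)}] \textbf{\emph{Boundedness.}} The function $f$ is holomorphic and $\|f\|\le1$ on $\K$.
\item[{\bf 2)}] \textbf{\emph{von Neumann inequality.}} We have $\|f(S)\|\le 1$ for every triple $S$ of simultaneously diagonalizable contractive matrices with joint eigenvalues in $\K$.
\item[{\bf 3)}] \textbf{\emph{Agler-Nevanlinna factorization.}} There are Hilbert spaces $E_j$ and functions $F_j:\K\to B(\CC^N,E_j)$ such that, for $x,y\in\K$,
\begin{equation}\label{E:factor}
I-f(x)^*f(y)=\sum_{j=1}^3(1-\overline{x_j}y_j)F_j(x)^*F_j(y).
\end{equation}
\item[{\bf 4)}] \textbf{\emph{Transfer function realization.}} There are a Hilbert space $E=E_1\oplus E_2\oplus E_3$ and a unitary $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ on $E\oplus\CC^N$ such that, with $Z(z)=\bigoplus_j z_jI_{E_j}$,
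\begin{equation}\label{E:transfer}
f(z)=D+CZ(z)(I-AZ(z))^{-1}B,\qquad z\in\K.
\end{equation}
\end{itemize}
\end{thm}

The right side of (\ref{E:transfer}) is holomorphic and bounded by $1$ on $\DD^3$. Thus $\K\times\{0\}$ is a counterexample to the analog of Theorem~\ref{T:am} in $\DD^n$ for every $n\geq3$. Our second theorem says that in $\DD^3$ there are no others. It makes no assumption of algebraicity, smoothness or boundary regularity.

\begin{thm}\label{T:class}
For a nonempty relatively polynomially convex set $V\subset\DD^3$ the following are equivalent.
\begin{itemize}
\item[{\bf 1)}] $V$ has the polynomial extension property.
\item[{\bf 2)}] $V$ is a retract, or the image of $\K$ under an automorphism of $\DD^3$.
\item[{\bf 3)}] $V$ is an analytic subvariety, and every bounded holomorphic matrix-valued function on $V$ has a holomorphic extension to $\DD^3$ of the same norm.
\end{itemize}
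\end{thm}

Theorem~\ref{T:main} is proved in Section~\ref{S:main}. The new implication is that (1) implies (2); the others follow \cite{agler,jury}. We attach to the triple $S$ a Hermitian pencil, and show that the three contractivity conditions confine the eigenvalues of the pencil to $\overline\K$. Pencils of this kind occur in Liv\v sic's theory \cite{lkmv} and in the theory of the symmetrized bidisk \cite{ay,bpr}. The reduction of a von Neumann inequality to a determinantal curve is an idea from \cite{am2,ps}. Theorem~\ref{T:class} is proved in Section~\ref{S:unique}, without using the earlier classification results. Section~\ref{S:examples} gives a version of Theorem~\ref{T:main} for convex polygons, and Section~\ref{S:further} contains a dilation theorem.

\section{Preliminaries}\label{S:prelim}
\subsection{Coordinates on $\K$}
Let $\HH$ be the upper half-plane and let $\omega=e^{i\pi/3}$. The map
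\begin{equation*}
\kappa(z)=\frac{z-\omega}{\omega z-1}=\overline\omega\,\frac{z-\omega}{z-\overline\omega}
\end{equation*}
takes $\DD$ conformally onto $\HH$. Since
\begin{equation*}
\prod_j(z_j-\omega)-\prod_j(z_j-\overline\omega)
=i\sqrt3\Big(\sum_j z_j-\sum_{j<k}z_jz_k\Big),
\end{equation*}
the coordinates $w_j=\kappa(z_j)$ identify $\K$ with
\begin{equation}\label{E:toric}
\{w\in\HH^3: w_1w_2w_3=-1\}.
\end{equation}

For an open convex set $\Pi\subset\RR^2$, put
\begin{equation*}
\Omega_\Pi=\{(\lambda,\alpha+\beta\lambda):\lambda\in\HH,\ (\alpha,\beta)\in\Pi\}.
\end{equation*}
This is a domain in $\CC^2$, because $(\lambda,\alpha,\beta)\mapsto(\lambda,\alpha+\beta\lambda)$ is a homeomorphism of $\HH\times\RR^2$ onto $\HH\times\CC$. Let $\Delta$ be the triangle $\{\alpha>0,\ \beta>0,\ \alpha+\beta<1\}$.

\begin{prop}\label{P:coords}
The formulas
\begin{equation}\label{E:coords}
w_1=\frac{\lambda-\mu}{\mu},\qquad w_2=\frac{\mu}{1-\mu},\qquad w_3=\frac{\mu-1}{\lambda-\mu}
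\end{equation}
define a biholomorphic map of $\Omega_\Delta$ onto the surface (\ref{E:toric}). In particular $\K$ is a connected complex manifold.
\end{prop}
\begin{proof}
The product of the three expressions is $-1$. Their imaginary parts are positive multiples of
\begin{equation}\label{E:three}
\im(\overline\mu\lambda),\qquad \im\mu,\qquad \im\lambda-\im(\overline\mu\lambda)-\im\mu,
\end{equation}
and the denominators in (\ref{E:coords}) are nonzero when these three numbers are positive. If $\mu=\alpha+\beta\lambda$, the numbers are $\alpha\im\lambda$, $\beta\im\lambda$ and $(1-\alpha-\beta)\im\lambda$. So $\Omega_\Delta$ is mapped into (\ref{E:toric}). Conversely, for $w$ in (\ref{E:toric}) the equations (\ref{E:coords}) have the unique solution $\mu=w_2/(1+w_2)$, $\lambda=(1+w_1)\mu$. The numbers (\ref{E:three}) are positive and have sum $\im\lambda$, so $(\lambda,\mu)\in\Omega_\Delta$.
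\end{proof}

The set $\K$ is relatively polynomially convex because it is algebraic. Some authors require the closure to be polynomially convex, so we check this as well.

\begin{prop}\label{P:notretract}
The set $\overline\K$ is polynomially convex, and $\K$ is not a retract of $\DD^3$.
\end{prop}
\begin{proof}
A point of $\widehat\K$ lies in $\overline\DD^3$ and satisfies the equation in (\ref{E:K}). Either one of its coordinates $w_j$ is $0$ and another is $\infty$, or all are finite and nonzero, with arguments in $[0,\pi]$ whose sum is $\pi$ or $3\pi$. Unless the sum is $3\pi$, the point is a limit of points of (\ref{E:toric}). If the sum is $3\pi$, the point lies in $\TT^3$. It is then a peak point for polynomials on $\overline\DD^3$, so it can belong to $\widehat\K$ only by belonging to $\overline\K$.

By the Schwarz lemma, the derivative at $0$ of a retraction onto $\K$ would be a contractive projection of $\ell^\infty_3$ onto $\{v_1+v_2+v_3=0\}$. Averaging over permutations of the coordinates gives such a projection which annihilates $(1,1,1)$. This projection sends $(1,-1,-1)$ to a vector of norm $4/3$, a contradiction.
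\end{proof}

\subsection{Functions of Hermitian pencils}
We use Rellich's theorem in the following form \cite[Chapter II, \S6]{kato}. If $P,Q$ are Hermitian matrices and $t\in\RR$, then in a complex neighborhood of $t$ there is an invertible holomorphic matrix function $U$, unitary at real points, such that $U(\lambda)^{-1}(P+\lambda Q)U(\lambda)$ is diagonal.

\begin{lem}\label{L:pencil}
Let $P,Q$ be Hermitian matrices such that $(\langle Pe,e\rangle,\langle Qe,e\rangle)$ lies in $\Pi$ for every unit vector $e$. If $f:\Omega_\Pi\to M_N$ is holomorphic and bounded by $1$, then
\begin{equation*}
\Phi(\lambda)=f(\lambda,P+\lambda Q)
\end{equation*}
is holomorphic and bounded by $1$ on $\HH$.
\end{lem}
\begin{proof}
An eigenvalue $\mu$ of $P+\lambda Q$ with unit eigenvector $e$ equals $\langle Pe,e\rangle+\lambda\langle Qe,e\rangle$, so $(\lambda,\mu)\in\Omega_\Pi$. Hence $\Phi$ is defined, entry by entry, by the Riesz functional calculus in the second variable. The contour can be kept fixed locally in $\lambda$, so $\Phi$ is holomorphic.

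Let $t\in\RR$ and take $U$ as in Rellich's theorem. For $\lambda\in\HH$ near $t$, conjugation by $I\otimes U(\lambda)$ turns $\Phi(\lambda)$ into a direct sum of values of $f$. Therefore
\begin{equation*}
\|\Phi(\lambda)\|\le\|U(\lambda)\|\,\|U(\lambda)^{-1}\|\longrightarrow1\qquad(\lambda\to t).
\end{equation*}
The same argument applies at $\infty$, using the pencil $Q+\lambda^{-1}P$. The maximum principle finishes the proof.
\end{proof}

\section{Main Theorem}\label{S:main}
We prove the four implications of Theorem~\ref{T:main} in cyclic order. For an operator $X$ we write $\im X=(X-X^*)/2i$.

\subsection{1 implies 2}\label{SS:vn}
\begin{proof}
Identify $\K$ with $\Omega_\Delta$, and write the joint eigenvalues of $S$ as $x_a=(\lambda_a,\mu_a)$. Let $X$ and $Y$ act on $H_a$ as multiplication by $\lambda_a$ and $\mu_a$ respectively. Since $S_j$ is a contraction, $\im\kappa(S_j)\ge0$. By (\ref{E:coords}), the operators $\kappa(S_j)$ are
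\begin{equation*}
(X-Y)Y^{-1},\qquad Y(I-Y)^{-1},\qquad (Y-I)(X-Y)^{-1}.
\end{equation*}
The identity $p^*\im(qp^{-1})p=\im(p^*q)$ now shows that
\begin{equation}\label{E:W}
W_1=\im(Y^*X),\qquad W_2=\im Y,\qquad \im X-W_1-W_2
\end{equation}
are all positive semidefinite. Put $\Gamma=(\im X)^{1/2}$. There are then Hermitian operators $P,Q$ on the range of $\Gamma$ with
\begin{equation}\label{E:PQ}
W_1=\Gamma P\Gamma,\qquad W_2=\Gamma Q\Gamma,\qquad P,Q\ge0,\qquad P+Q\le I.
\end{equation}

For $e\in H_a$ we have
\begin{multline*}
2i(W_1+\lambda_aW_2-\mu_a\im X)e\\
=(\lambda_aY^*-\mu_aX^*)e+\lambda_a(\mu_a-Y^*)e-\mu_a(\lambda_a-X^*)e=0.
\end{multline*}
Since $\Gamma$ is injective on its range, it follows that
\begin{equation}\label{E:eigen}
(P+\lambda_aQ)\Gamma e=\mu_a\Gamma e,\qquad e\in H_a.
\end{equation}

Fix $(\alpha_0,\beta_0)\in\Delta$ and $0<r<1$. By (\ref{E:PQ}), the operators $rP+(1-r)\alpha_0I$ and $rQ+(1-r)\beta_0I$ satisfy the hypothesis of Lemma~\ref{L:pencil} with $\Pi=\Delta$. Let $\Phi$ be the resulting function on $\HH$, and put
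\begin{equation*}
x_a^r=\big(\lambda_a,\ r\mu_a+(1-r)(\alpha_0+\beta_0\lambda_a)\big)\in\Omega_\Delta.
\end{equation*}
Take vectors $\xi_a\in\CC^N\otimes H_a$, and set $\xi_a'=(f(x_a^r)\otimes I)\xi_a$ and $\eta_a=(I\otimes\Gamma)\xi_a$. By (\ref{E:eigen}),
\begin{equation*}
\Phi(\lambda_a)\eta_a=(I\otimes\Gamma)\xi_a'.
\end{equation*}
From $\Gamma^2=\im X$ we get $2i\langle\eta_a,\eta_b\rangle=(\lambda_a-\overline{\lambda_b})\langle\xi_a,\xi_b\rangle$, and the corresponding identity holds for the vectors $\xi_a'$. Consequently
\begin{equation*}
\Big\|\sum_a\xi_a\Big\|^2-\Big\|\sum_a\xi_a'\Big\|^2
=\sum_{a,b}\frac{2i}{\lambda_a-\overline{\lambda_b}}
\big\langle(I-\Phi(\lambda_b)^*\Phi(\lambda_a))\eta_a,\eta_b\big\rangle .
\end{equation*}
The right side is nonnegative, being the Pick form of a contractive holomorphic function on $\HH$. Letting $r\to1$ gives $\|f(S)\|\le1$.
\end{proof}

\subsection{2 implies 3}
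\begin{proof}
Fix a finite set $\Lambda\subset\K$. Let $\mathcal C$ be the cone of block matrices
\begin{equation*}
\Big[\sum_j(1-\overline{x_j}y_j)\Gamma_j(x,y)\Big]_{x,y\in\Lambda},
\end{equation*}
where the $\Gamma_j$ are positive semidefinite $M_N$-valued kernels on $\Lambda$. The diagonal blocks of such a matrix give bounds on the $\Gamma_j$, so $\mathcal C$ is closed. It contains every positive semidefinite matrix, as one sees by taking a Schur product with the kernel $(1-\overline{x_1}y_1)^{-1}$.

Suppose that $M=[I-f(x)^*f(y)]$ is not in $\mathcal C$. There is a Hermitian linear functional $\ell$ with $\ell\ge0$ on $\mathcal C$ and $\ell(M)<0$. As $\ell$ is positive, its coefficients form a Gram matrix:
\begin{equation*}
\ell(R)=\sum_{x,y\in\Lambda}\sum_{s,t=1}^N R(x,y)_{st}\,\langle e_{yt},e_{xs}\rangle
\end{equation*}
for some vectors $e_{xs}$ spanning a finite-dimensional Hilbert space $H$. Taking $\Gamma_j(x,y)_{st}=\overline{c_{xs}}c_{yt}$ for one $j$, and the other kernels zero, gives
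\begin{equation*}
\Big\|\sum_{x,s}x_jc_{xs}e_{xs}\Big\|\le\Big\|\sum_{x,s}c_{xs}e_{xs}\Big\|
\end{equation*}
for all scalars $c_{xs}$. Hence $S_je_{xs}=x_je_{xs}$ defines a triple of the kind appearing in (2). Let $\epsilon_s$ be the standard basis of $\CC^N$ and $\xi=\sum_{x,s}\epsilon_s\otimes e_{xs}$. Then
\begin{equation*}
\|\xi\|^2-\|f(S)\xi\|^2=\ell(M)<0,
\end{equation*}
contrary to (2). So $M\in\mathcal C$.

The kernels representing $M$ satisfy
\begin{equation*}
\|\Gamma_j(x,y)\|^2\le(1-|x_j|^2)^{-1}(1-|y_j|^2)^{-1},
\end{equation*}
independently of $\Lambda$. By Tychonoff's theorem they converge pointwise along a subnet as $\Lambda$ increases to $\K$. The limits are positive semidefinite kernels on $\K$, and factoring them as $F_j(x)^*F_j(y)$ gives (\ref{E:factor}).
\end{proof}

\subsection{3 implies 4}
\begin{proof}
Let $F$ be the column with entries $F_j$. Equation (\ref{E:factor}) says that
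\begin{equation*}
\begin{pmatrix}Z(y)F(y)\xi\\ \xi\end{pmatrix}\longmapsto
\begin{pmatrix}F(y)\xi\\ f(y)\xi\end{pmatrix},\qquad y\in\K,\ \xi\in\CC^N,
\end{equation*}
preserves inner products. After enlarging $E_1$, this map extends to a unitary $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$. Then $F=AZF+B$ and $f=CZF+D$. Since $\|Z(y)\|<1$ we can eliminate $F$, and the result is (\ref{E:transfer}).
\end{proof}

\subsection{4 implies 1}
\begin{proof}
If $\|Z\|<1$ and $G=D+CZ(I-AZ)^{-1}B$, unitarity gives
\begin{equation}\label{E:defect}
I-G^*G=B^*(I-Z^*A^*)^{-1}(I-Z^*Z)(I-AZ)^{-1}B\ge0.
\end{equation}
So the right side of (\ref{E:transfer}) is holomorphic and bounded by $1$ on all of $\DD^3$.
\end{proof}

\section{Uniqueness of $\K$}\label{S:unique}
In Theorem~\ref{T:class}, (2) implies (3) by Theorem~\ref{T:main} and the first example of the introduction, and (3) clearly implies (1). In this section we prove that (1) implies (2). We use standard facts about analytic sets, for which see \cite{chirka}. In particular, the complement of a proper subvariety in an irreducible variety is connected and dense.

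Let $V\subset\DD^n$ be an extension set. If $a\in\DD^n\setminus V$, choose a polynomial $p$ with $|p(a)|>\sup_V|p|$ and a norm preserving extension $G$. Then $p-G$ vanishes on $V$ but not at $a$. Hence $V$ is an analytic subvariety, as observed in \cite{am}. By uniform approximation and normal families, the extension property passes from polynomials to the polydisk algebra. That algebra also defines the same hull. It follows that automorphisms of $\DD^n$ take extension sets to extension sets.

\subsection{Balanced directions}
Write $\|\cdot\|$ for the $\ell^\infty$ norm on $\CC^n$. For $a\ne0$ define
\begin{gather*}
J(a)=\{j:|a_j|=\|a\|\},\qquad
\zeta_a(z)=\frac{\|a\|}{|J(a)|}\sum_{j\in J(a)}\frac{z_j}{a_j},\\
L(a)=\{z\in\CC^n: z_j/a_j\text{ is the same for all }j\in J(a)\},\\
U(a)=\{z\in L(a)\setminus\{0\}: |z_j|<|\zeta_a(z)|\text{ for all }j\notin J(a)\}.
\end{gather*}
On $L(a)$ we have $|z_j|=|\zeta_a(z)|$ for $j\in J(a)$. The set $U(a)$ is open in $L(a)$ and contains $a$. If $b\ne0$ lies in $\overline{U(a)}\setminus U(a)$, then
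\begin{equation}\label{E:boundary}
J(b)\supsetneq J(a),\qquad L(b)\subset L(a),\qquad L(b)\cap U(a)=\emptyset.
\end{equation}

The next lemma is a local form of the perturbation argument of Thomas \cite{thomas} and Kosi\'nski--McCarthy \cite{km1,km2}.

\begin{lem}\label{L:isolated}
Suppose that $0\in V$ and $a\ne0$.
\begin{enumerate}
\item If $a\in V$, then $a$ is not isolated in $V\cap L(a)$.
\item If $0$ is a regular point of $V$ and $a\in T_0V$, then $0$ is not isolated in $V\cap L(a)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $b=a$ in the first case and $b=0$ in the second, and suppose that $b$ is isolated. Then $b$ is also isolated in the compact polynomially convex set $Y=\widehat V\cap L(a)$. By the Oka--Weil theorem there is a polynomial $h$ with $h(b)=1$ and $|h|<1/2$ on $Y\setminus\{b\}$.

On $\widehat V$ we have $|\zeta_a|\le1$, with equality only at points of $Y\setminus\{b\}$. So $|\zeta_a|$ is bounded away from $1$ on the compact set $\widehat V\cap\{|h|\ge1/2\}$. For small $\varepsilon>0$ the polynomial $\zeta_a(1+\varepsilon h)$ is therefore bounded by $1+\varepsilon/2$ on $V$. Let $G$ be a norm preserving extension. Then $G(0)=0$. Moreover $G(a)=(1+\varepsilon)\|a\|$ in the first case, and $dG_0(a)=(1+\varepsilon)\|a\|$ in the second. Both contradict the Schwarz lemma.
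\end{proof}

\begin{lem}\label{L:proper}
Let $C$ be an irreducible subvariety of $\DD^n$ of positive dimension contained in $\overline{U(a)}$. Then $\|z\|=|\zeta_a(z)|$ on $C$, the map $\zeta_a:C\to\DD$ is proper and onto, and $0\in C$.
\end{lem}
\begin{proof}
The identity holds on $\overline{U(a)}$, and it implies properness because $C$ is closed in $\DD^n$. As $C$ is not compact, $\zeta_a$ is not constant on $C$. Its image is therefore both open and closed in $\DD$. The only point which can be mapped to $0$ is the origin.
\end{proof}

\begin{prop}\label{P:irred}
Every extension set $V\subset\DD^n$ is irreducible.
\end{prop}
\begin{proof}
Suppose that some irreducible component $W$ omits a point of $V$. We may take that point to be $0$. Let $W^\circ$ be the set of points of $W$ lying on no other component, and choose $a\in W^\circ$ with $|J(a)|$ as large as possible. By Lemma~\ref{L:isolated} there is an irreducible component $C$ of $V\cap L(a)$ through $a$ of positive dimension. Since $a\in W^\circ$ we have $C\subset W$, and $C\cap W^\circ$ is connected and dense in $C$.

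The set $U(a)\cap C\cap W^\circ$ is nonempty and open in $C\cap W^\circ$. It is also closed there, by (\ref{E:boundary}) and the choice of $a$. Hence $C\subset\overline{U(a)}$. Lemma~\ref{L:proper} gives $0\in C\subset W$, a contradiction.
\end{proof}

\subsection{A criterion for retracts}
Retracts can be recognized from a single tangent space.

\begin{prop}\label{P:retract}
Let $V\subset\DD^n$ be an extension set of dimension $k\ge1$, and let $0$ be a regular point of $V$. If $\|v\|=\max_{j\le k}|v_j|$ for all $v\in T_0V$, then $V$ is a retract.
\end{prop}
\begin{proof}
Let $\pi$ be the projection onto the first $k$ coordinates. It is bijective on $T_0V$, so $\pi|_V$ has a holomorphic inverse $\gamma$ near $0$. Fix $\theta\in\TT^k$ and let $v=d\gamma_0(\theta)$. Then $\|v\|=1$ and $J(v)\supset\{1,\dots,k\}$. Near $0$, the set $V\cap L(v)$ is therefore contained in the smooth curve $t\mapsto\gamma(t\theta)$. By Lemma~\ref{L:isolated}(2) it coincides with that curve near $0$. Let $C$ be the irreducible component of $V\cap L(v)$ containing the curve. It has dimension one and meets $U(v)$.

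We claim that $C\subset\overline{U(v)}$. Remove from $C$ the origin and the points lying on other components of $V\cap L(v)$. What remains is a connected dense subset $C^\circ$. If $C^\circ\not\subset U(v)$, there is a point $b\in C^\circ$ in $\overline{U(v)}\setminus U(v)$. By Lemma~\ref{L:isolated}(1), $b$ is not isolated in $V\cap L(b)$, and by (\ref{E:boundary}) this set lies in $C$ near $b$. As $C$ is an irreducible curve, we get $C\subset L(b)$. This is impossible, since $L(b)$ does not meet $U(v)$. The claim follows.

By Lemma~\ref{L:proper}, $\zeta_v:C\to\DD$ is proper and its only zero is the origin. This zero is simple, because $\zeta_v(\gamma(t\theta))=t$. So $\zeta_v$ has degree one on the normalization of $C$. Its inverse extends $t\mapsto\gamma(t\theta)$ holomorphically to $\DD$, and the extension has norm $|t|$ at $t$.

Write $\gamma=\sum\gamma_m$ as a series of homogeneous polynomials. Cauchy's estimates now give $\|\gamma_m\|\le1$ on $\TT^k$, so the series converges on $\DD^k$. Also $\|\gamma\|\le r$ on $r\TT^k$, so $\gamma(\DD^k)\subset\DD^n$. The graph $\gamma(\DD^k)$ and $V$ are irreducible subvarieties which agree near $0$, hence they are equal. The map $\gamma\circ\pi$ is a retraction onto $V$.
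\end{proof}

When $k=1$ the hypothesis always holds after an automorphism, so we obtain the result of \cite{km2,mac} without the assumption of algebraicity.

\begin{cor}\label{C:curves}
Every one-dimensional extension set in $\DD^n$ is a retract.
\end{cor}

\subsection{Surfaces in the tridisk}
We need a local lemma on surfaces containing many M\"obius curves. It is close in spirit to the rigidity theorem of Falla Luza and Loray \cite{fl} for three fibrations transverse to a rational curve.

\begin{lem}\label{L:mobius}
Let $g$ be holomorphic near $0\in\CC^2$, with $g(0)=0$ and both first partial derivatives nonzero at $0$. Let $\varphi_\eta,\psi_\eta$ be M\"obius maps fixing $0$ and depending holomorphically on $\eta$ near $0\in\CC$, with $\eta\mapsto\varphi_\eta$ nonconstant. Suppose that
\begin{equation*}
g(u,\varphi_\eta(u))=\psi_\eta(u)
\end{equation*}
for small $u,\eta$. Then, after a M\"obius change of each of the three coordinates fixing $0$, the graph of $g$ is given near $0$ by
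\begin{equation}\label{E:normal}
w(1+\tau^2xy)=x+y
\end{equation}
for some constant $\tau$.
\end{lem}
\begin{proof}
Scaling the coordinates makes the linear part of $g$ equal to $x+y$. Changes of the form $x\mapsto x/(1+cx)$ in the three coordinates alter the quadratic part by arbitrary multiples of $x^2$, $y^2$ and $(x+y)^2$. We may thus assume that the graph is
\begin{equation*}
w=x+y+g_3(x,y)+g_4(x,y)+\cdots,
\end{equation*}
with $g_m$ homogeneous of degree $m$. Comparing terms of orders one and two shows that the curves have the form
\begin{equation}\label{E:curves}
y=\frac{sx}{1-\tau(1+s)x},\qquad w=\frac{(1+s)x}{1-\tau sx}.
\end{equation}
Here $s\ne0,-1$ and $\tau$ are holomorphic functions of $\eta$, not both constant. Put $p(s)=g_3(1,s)$ and $q(s)=g_4(1,s)$. The terms of orders three and four give
\begin{gather}
-s(1+s)\tau^2=p(s),\label{E:order3}\\
\tau\big[(1+2s)p(s)-s(1+s)p'(s)\big]=q(s).\label{E:order4}
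\end{gather}

If $s$ were constant, then $\tau$ would be constant by (\ref{E:order3}). So we may use $s$ as the parameter on a small open set. By (\ref{E:order3}), the bracket in (\ref{E:order4}) equals $s^2(1+s)^2\,d(\tau^2)/ds$. Suppose that $\tau$ is not constant. Then the bracket is a nonzero polynomial, so $\tau$ is a rational function of $s$. Since $\deg p\le3$, (\ref{E:order3}) shows that all poles of $\tau^2$ on the Riemann sphere are simple. Hence $\tau$ has no poles, a contradiction.

So $\tau$ is constant. With $d=1-\tau(1+s)x$, the curves (\ref{E:curves}) satisfy
\begin{equation*}
x+y=\frac{(1+s)x(1-\tau x)}{d},\qquad 1+\tau^2xy=\frac{(1-\tau x)(1-\tau sx)}{d},
\end{equation*}
and therefore (\ref{E:normal}). They sweep out an open part of the graph, so (\ref{E:normal}) holds near $0$ by the identity theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:class}]
Let $V\subset\DD^3$ be an extension set which is not a retract. By Proposition~\ref{P:irred} and Corollary~\ref{C:curves}, it is an irreducible surface. Move a regular point to $0$ and write $T_0V=\{\sum c_jv_j=0\}$. If one $|c_j|$ were at least the sum of the other two, Proposition~\ref{P:retract} would apply after a permutation. Hence $|c_1|,|c_2|,|c_3|$ are the sides of a nondegenerate triangle. In particular, near $0$ the set $V$ is a graph $z_3=g(z_1,z_2)$, and both first derivatives of $g$ are nonzero at $0$.

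\emph{Step 1: disks in $V$.} For small $t\in\CC$ let $b=(0,t,g(0,t))$. Move $b$ to the origin by the maps $(z_j-b_j)/(1-\overline{b_j}z_j)$. The new tangent plane is $\{\sum c_j(t)v_j=0\}$, where we may take $c_j(t)$ real analytic in $t$ with $c_j(0)=c_j$. Because the triangle is nondegenerate, there are unimodular real analytic functions $e(t),e'(t)$ with $c_1(t)+c_2(t)e(t)+c_3(t)e'(t)=0$. The space $L(1,e,e')$ is a line. By Lemma~\ref{L:isolated}(2) and the identity theorem, its intersection with $\DD^3$ lies in the image of $V$. Thus $V$ contains the disks
\begin{equation}\label{E:disks}
u\longmapsto\Big(u,\ \frac{eu+t}{1+\overline t eu},\ \frac{e'u+b_3}{1+\overline{b_3}e'u}\Big),\qquad u\in\DD.
\end{equation}

\emph{Step 2: an equation for $V$.} Substituting (\ref{E:disks}) into $z_3=g(z_1,z_2)$ gives an identity of convergent power series in $u,t,\overline t$. It remains true when $\overline t$ is replaced by an independent variable $\eta$ and $t$ is set equal to $0$. Then $b_3$ becomes $0$, while $e,e',\overline{b_3}$ become holomorphic functions of $\eta$, the first two nonvanishing. We obtain the hypothesis of Lemma~\ref{L:mobius}, with
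\begin{equation*}
\varphi_\eta(u)=\frac{eu}{1+\eta eu}.
\end{equation*}
These maps are distinct for distinct $\eta$. Equation (\ref{E:normal}) defines an irreducible surface of degree $(1,1,1)$ in $(\mathbb P^1)^3$, since $x+y$ and $1+\tau^2xy$ are coprime as forms of degree $(1,1)$. So $V$ lies in an irreducible surface $\Sigma=\{R=0\}$, where $R$ has degree one in each $z_j$ and $dR_0\neq0$.

The disks (\ref{E:disks}) extend to infinitely many distinct curves in $\Sigma$, each invariant under the reflection $(z_j)\mapsto(1/\overline{z_j})$. Two distinct irreducible surfaces share only finitely many curves, so $\Sigma$ is invariant. After multiplying $R$ by a constant we have $R(z)=z_1z_2z_3\overline{R(1/\overline z)}$. Since $R(0)=0$, we may rescale the $c_j$ by a common factor to get
\begin{equation*}
R=(c_1z_1+c_2z_2+\overline{c_3}z_1z_2)+z_3(c_3+\overline{c_2}z_1+\overline{c_1}z_2)=:R_0+z_3R_1.
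\end{equation*}

\emph{Step 3: identification with $\K$.} By the strict triangle inequalities, $R_1$ has two zeros on $\TT^2$, and they differ in both coordinates. As $R_0=z_1z_2\overline{R_1}$ on $\TT^2$, they are also zeros of $R_0$. Choose conformal maps $w_1(z_1)$ and $w_2(z_2)$ of $\DD$ onto $\HH$ which send these two points to $(0,\infty)$ and $(\infty,0)$. A form of degree $(1,1)$ vanishing at both is a combination of $w_1w_2$ and $1$. Hence $\Sigma$ has the equation
\begin{equation*}
w_1w_2=m(z_3)
\end{equation*}
with $m$ linear fractional, and $m$ is nonconstant because $\Sigma$ is irreducible. Reflection invariance shows that $m(\TT)=\RR\cup\{\infty\}$, so $m(\DD)=\pm\HH$. Replacing $(w_1,w_2)$ by $(-1/w_1,-1/w_2)$ replaces $m$ by $1/m$, so we may assume $m(\DD)=\HH$. With $w_3=-1/m(z_3)$, the set $\Sigma\cap\DD^3$ becomes (\ref{E:toric}). This is a connected manifold of dimension two, so it is equal to $V$.
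\end{proof}

\section{Examples}\label{S:examples}
The triangle $\Delta$ can be replaced by other polygons. Let $\Pi$ be a bounded open convex polygon with $m$ sides, none parallel to the $\alpha$-axis, and write
\begin{equation*}
\Pi=\{(\alpha,\beta):\varepsilon_j(\alpha+t_j\beta-s_j)>0,\ j=1,\dots,m\},\qquad\varepsilon_j=\pm1.
\end{equation*}
If $\mu=\alpha+\beta\lambda$, then $\im\big((\overline\mu-s_j)(\lambda-t_j)\big)=(\alpha+t_j\beta-s_j)\im\lambda$. We therefore have a holomorphic map $\sigma:\Omega_\Pi\to\DD^m$ given by
\begin{equation*}
\sigma_j(\lambda,\mu)=\kappa^{-1}\Big(\varepsilon_j\frac{\lambda-t_j}{\mu-s_j}\Big).
\end{equation*}

\begin{prop}
Every holomorphic $f:\Omega_\Pi\to M_N$ bounded by $1$ has the form $G\circ\sigma$, where $G$ is the transfer function of a unitary colligation in $m$ variables. In particular $\|G\|\le1$ on $\DD^m$.
\end{prop}
\begin{proof}
The level sets of $\sigma_j$ lie on complex lines through $(t_j,s_j)$. Take two adjacent sides, with common vertex $(\alpha,\beta)$. The line joining the two corresponding points $(t_j,s_j)$ is $\mu=\alpha+\beta\lambda$, which misses $\Omega_\Pi$. So $\sigma$ is injective, and $f$ may be regarded as a function on $\sigma(\Omega_\Pi)$.

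Let $S$ be an $m$-tuple of simultaneously diagonalizable contractive matrices with joint eigenvalues in this set. Define $X,Y,W_1,W_2$ as in Section~\ref{SS:vn}. Contractivity now gives
\begin{equation*}
\varepsilon_j(W_1+t_jW_2-s_j\im X)\ge0,\qquad j=1,\dots,m.
\end{equation*}
Since $\Pi$ is bounded, for large $c$ each of the functions $1$, $c\pm\alpha$, $c\pm\beta$ is a nonnegative combination of the functions defining $\Pi$. Thus $\im X\ge0$ and $\pm W_1,\pm W_2\le c\im X$. It follows that $W_1=\Gamma P\Gamma$ and $W_2=\Gamma Q\Gamma$ for Hermitian $P,Q$ on the range of $\Gamma$, and that $(\langle Pe,e\rangle,\langle Qe,e\rangle)\in\overline\Pi$ for unit vectors $e$. This replaces (\ref{E:PQ}). The rest of Section~\ref{S:main} applies as written, with $\Pi$ for $\Delta$ and $m$ variables for three.
\end{proof}

When $\Pi$ is a disk, $\Omega_\Pi$ is biholomorphic to the symmetrized bidisk. The surface $\K$ is thus a triangular analog of that domain, and $(P,Q)$ plays the role of the fundamental operator of \cite{bpr}.

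\section{Further results}\label{S:further}
The inequality in Theorem~\ref{T:main} extends from matrices to operators, and gives a dilation theorem for three commuting contractions.

\begin{thm}
Let $T_1,T_2,T_3$ be commuting contractions on a Hilbert space, each of spectral radius less than $1$, such that
\begin{equation*}
T_1+T_2+T_3=T_1T_2+T_2T_3+T_3T_1.
\end{equation*}
Then $\|p(T)\|\le\sup_\K\|p\|$ for every matrix-valued polynomial $p$. Moreover $T$ has a power dilation to three commuting unitaries satisfying the same equation.
\end{thm}
\begin{proof}
Suppose that $\sup_\K\|p\|\le1$, and let $G$ be the extension (\ref{E:transfer}) of $p|_\K$. The polynomial $R=\sum z_j-\sum_{j<k}z_jz_k$ has nonvanishing gradient on $\K$, so $p-G=RG_1$ with $G_1$ holomorphic on $\DD^3$. Power series convergent on $\DD^3$ converge absolutely at $T$. Hence $p(T)=G(T)=\lim_{r\to1}G(rT)$. Applying (\ref{E:defect}) to the amplified colligation with $Z=\bigoplus_jI_{E_j}\otimes rT_j$ gives $\|G(rT)\|\le1$.

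Each point of $\K$ lies on an analytic disk $\lambda\mapsto(\lambda,\alpha+\beta\lambda)$, along which all three functions (\ref{E:coords}) are automorphisms of $\HH$. So $\sup_\K\|p\|$ is the maximum of $\|p\|$ on $\overline\K\cap\TT^3$. By Arveson's extension theorem and Stinespring's theorem (see \cite{paulsen}), the unital completely contractive map $p\mapsto p(T)$ is the compression of a $*$-representation of $C(\overline\K\cap\TT^3)$. The images of the coordinate functions are the required unitaries.
\end{proof}

We have not classified extension sets in four or more variables. Propositions~\ref{P:irred} and \ref{P:retract} apply there, but the pencil argument is special to surfaces, and it does not decide the following case.

\begin{ques}
Is $\K\times\DD$ an extension set in $\DD^4$?
\end{ques}

\end{document}
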